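\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\PP}{\mathbf P}
\newcommand{\CC}{\mathbf C}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\Cr}{\mathcal C}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\tX}{\widetilde X}
\newcommand{\ttau}{\widetilde\tau}

\begin{document}

\title[Zariski's problem for surfaces]{Zariski's problem for surfaces\\ and tori in the Cremona groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be any field of characteristic zero. We prove that a surface $S$ over $k$ is rational if $S\times\PP^1$ is rational. More generally, for a minimal geometrically rational surface with $K_S^2\leqslant4$, the birational type of $S\times\PP^1$ determines the nontrivial part of the rational Galois representation on the Picard group. Then we show that $S\times\PP^2$ is rational for every stably rational quartic del Pezzo surface, so that the nonrational ones need exactly two extra variables. This answers a question of Tschinkel and Zhang. As an application, all maximal split tori in the Cremona group of rank $3$ over $k$ are conjugate, while the Cremona group of rank $4$ over $\QQ$ contains a nonlinearizable one-dimensional split torus. Finally, every torus in a complex Cremona group that moves at most three of the variables is linearizable, and three cannot be replaced by four.
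\end{abstract}

\maketitle

\section{Introduction}

A split torus in the Cremona group $\Cr_n(k)$ is linearizable exactly when its invariant field is pure over $k$; see \cite[Theorem 4]{Pop11} and Lemma \ref{tor} below. For one-dimensional tori this turns the birational linearization problem into the problem of Zariski (see \cite{Nag67}, \cite{BCSS85}): if $X\times\PP^1$ is rational, must $X$ be rational?

The answer is positive for curves by L\"uroth's theorem, and for surfaces over an algebraically closed field by Castelnuovo's theorem. Over other fields Castelnuovo's theorem fails, and there are stably rational nonrational surfaces. The first ones were found in \cite{BCSS85}; they become rational after adding three variables, and Shepherd-Barron \cite{SB04} lowered this number to two. These surfaces are the source of Popov's $(n-3)$-dimensional maximal tori in $\Cr_n(\CC)$, $n\geqslant5$, see \cite{Pop11}. Recently Tschinkel and Zhang \cite{TZ26} classified the stably rational quartic del Pezzo surfaces and asked how many variables they need. Their bound is eleven.

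The main result of this paper is that one variable never suffices: {\it Zariski's problem has a positive answer for all surfaces over all fields of characteristic zero}.

In Section \ref{inv} we attach to a geometrically rational threefold a character of the Galois group and prove that it is a birational invariant. In Section \ref{one} we compute this character for $S\times\PP^1$ up to an additive constant and deduce the main result (Theorems \ref{U} and \ref{Z}). No Gromov--Witten invariant has to be evaluated. A Weyl group acts on the quantum cohomology of $S\times\PP^1$ at all Galois invariant parameters, and its representation is such that it cannot move an idempotent.

In Section \ref{two} we show that two variables suffice for every stably rational quartic del Pezzo surface (Theorem \ref{dP}). So the answer to the question of Tschinkel and Zhang is two in all cases. Section \ref{tori} contains the applications to the Cremona groups.

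The method of Section \ref{inv} is that of the theory of atoms of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY25}, and it rests on Iritani's blowup theorem \cite{Iri23}. Equivariant versions are developed in \cite{CKK25} and \cite{Fay26}. That a local factor of dimension at least three obstructs rationality of a complex threefold is due to Cai \cite{Cai26} and to Cavenaghi, Katzarkov, Pomerleano and Zhang \cite{CKPZ26}. The closest earlier results concern complex threefolds; for instance, Gong and Xu \cite{GX26} prove that $Y\times\PP^1$ is nonrational for every smooth cubic threefold $Y$. That gives the conclusion of Theorem \ref{Z} for the surfaces over $\CC(t)$ whose function field is $\CC(Y)$. In Section \ref{two} we use a torsor under a two-dimensional torus, as \cite{SB04} does for one of the four Galois types. I also recall an online manuscript of T.~Rudd (2026), which I could not check, obtaining the bound two from linear sections of the universal torsor. So I claim no priority for the upper bound; its short proof is included to make the answer complete.

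Two related questions are not settled here. One is Zariski's problem for complex threefolds, i.e., linearizability of one-dimensional tori in $\Cr_4(\CC)$. The other is whether $S\times\PP^1\approx S'\times\PP^1$ always implies $S\approx S'$ for surfaces; Theorem \ref{U} recovers only discrete invariants.

\vskip 2mm
\noindent{\it Conventions, notation and some generalities}
\vskip 1mm

\noindent The field $k$ has characteristic zero, $\bar k$ is its algebraic closure, and $\Gamma:=\operatorname{Gal}(\bar k/k)$. Varieties, maps and rationality are understood over $k$ unless stated otherwise.
\begin{enumerate}[\hskip 5mm ---]
\item $\bar X:=X\times_k\bar k$, and $X\approx Y$ means that $X$ and $Y$ are birationally isomorphic.
\item ``Pure'' means ``purely transcendental''.
\item $\Cr_n(k):=\operatorname{Aut}_k k(x_1,\ldots,x_n)$, and $D_n$ is its diagonal torus. A subgroup is {\it linearizable} if it is conjugate to a subgroup of ${\rm GL}_n$.
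\item A finite-dimensional commutative algebra over an algebraically closed field is a product of local algebras, its {\it local factors}.
\end{enumerate}

A smooth projective surface $S$ is called {\it standard} if it is either a del Pezzo surface with $\operatorname{rk}\Pic S=1$, or a conic bundle over a curve of genus zero with $\operatorname{rk}\Pic S=2$. In the second case $\bar S$ has $8-K_S^2$ singular fibers, and we denote by $f$ the class of a geometric fiber. We use two classical facts, see \cite{Isk79} and \cite[\S4]{Isk96}:
\begin{enumerate}[\hskip 5mm\rm(a)]
\item every minimal geometrically rational surface is standard;
\item a smooth projective geometrically rational surface with $K_S^2\geqslant5$ and $S(k)\neq\varnothing$ is rational.
\end{enumerate}
For a standard surface, $(\Pic\bar S\otimes\QQ)^\Gamma$ is spanned by $K_S$, resp.\ by $K_S$ and $f$. We denote its orthogonal complement by $U(S)$. This is a $\Gamma$-module without nonzero invariants.

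\section{A birational invariant of threefolds}\label{inv}

In this section $\bar k$ is a subfield of $\CC$. For a smooth projective variety $X$ over $k$ put
\[
H(X):=H^{\rm even}(X(\CC),\CC).
\]
We shall only meet geometrically rational surfaces and threefolds, curves, finite schemes, and projective bundles over the last two. For all of them $H(X)$ is spanned by algebraic cycles. So it is the space of cycles on $\bar X$ with complex coefficients modulo numerical equivalence, and $\Gamma$ acts on it $\CC$-linearly through a finite quotient. This action commutes with cup products, and with pull-backs and push-forwards along $k$-morphisms. The stacks of stable maps, their virtual classes and evaluation maps are defined over $k$. Hence the genus zero Gromov--Witten invariants satisfy
\begin{equation}\label{gal}
\langle\gamma a_1,\ldots,\gamma a_m\rangle_{\gamma\beta}=\langle a_1,\ldots,a_m\rangle_\beta
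\qquad\text{for all }\gamma\in\Gamma,\ a_i\in H(X).
\end{equation}

Let $X$ be a smooth projective geometrically rational threefold. For a curve class $\beta$, let $[\beta]$ be the linear function it defines on $H^2(X)^\Gamma$. Let $t$ be the general element of $H(X)^\Gamma$, whose coordinates are regarded as variables. Let $\CC[[Q,t]]$ be the ring of formal series in these variables and in the monomials $Q^{[\beta]}$, $\beta$ effective. It is completed with respect to a $\Gamma$-invariant ample class, and it is a domain. The quantum product at $t$ is given by
\begin{equation}\label{prod}
(a\star b,c)=\sum_{\beta}\sum_{m\geqslant0}\frac{Q^{[\beta]}}{m!}\,
\langle a,b,c,\underbrace{t,\ldots,t}_{m}\rangle_\beta,\qquad a,b,c\in H(X).
\end{equation}
Thus the parameter is invariant, but the product is taken on all of $H(X)$.

Let $R_X\subset\CC[[Q,t]]$ be the $\CC$-algebra generated by the structure constants of $\star$. By the dimension axiom, its elements are finite sums of series homogeneous for the usual grading. By the unit, divisor and dimension axioms, each of them has the form
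\begin{equation}\label{form}
\sum_{[\beta]}Q^{[\beta]}e^{t\cdot\beta}p_{[\beta]}(t),\qquad\text{where every $p_{[\beta]}$ is a polynomial}.
\end{equation}
Embed $R_X$ in an algebraically closed field $\Omega$ and put $A(X):=(H(X)\otimes\Omega,\star)$. By \eqref{gal}, $\Gamma$ acts on $A(X)$ by $\Omega$-algebra automorphisms.

\begin{definition}
We denote by $\chi_X$ the character of $\Gamma$ on the sum of all local factors of $A(X)$ of dimension at least $3$.
\end{definition}

The values of $\chi_X$ lie in $\CC$ and do not depend on $\Omega$.

\begin{theorem}\label{bir}
If $X$ and $X'$ are smooth projective geometrically rational threefolds and $X\approx X'$, then $\chi_X=\chi_{X'}$. If $X$ is rational, then $\chi_X=0$.
\end{theorem}

We first state the result of Iritani that we need, for even cohomology. Let $X$ be a smooth projective complex variety and $\iota\colon Z\hookrightarrow X$ a smooth closed subvariety of pure codimension $r\geqslant2$. Let $\pi\colon\tX\to X$ be the blowup along $Z$ and $D$ the exceptional divisor. Put
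\[
\Lambda:=\CC((q^{-1/(2r-2)}))[[Q,\ttau]],
\]
where $Q^\beta$ are the Novikov monomials of $X$ and $\ttau$ is the general element of $H(\tX)$. The Novikov monomial of a class $\beta$ on $\tX$ is identified with $Q^{\pi_*\beta}q^{-D\cdot\beta}$, and that of a class $\beta$ on $Z$ with $Q^{\iota_*\beta}q^{-c_1(N_{Z/X})\cdot\beta/(r-1)}$. By \cite[Theorem 5.18 and Sect.\ 5.8]{Iri23} (see also \cite{Iri26}) there are elements
\[
\tau\in H(X)\otimes\Lambda,\qquad \varsigma_1,\ldots,\varsigma_{r-1}\in H(Z)\otimes\Lambda
\]
and an isomorphism of quantum $D$-modules
\[
\Psi\colon{\rm QDM}(\tX)\longrightarrow\tau^*{\rm QDM}(X)\oplus\bigoplus\nolimits_j\varsigma_j^*{\rm QDM}(Z)
\]
with the following properties.
\begin{enumerate}[\hskip 3mm\rm(i)]
\item $\Psi$ and $\Psi^{-1}$ contain only nonnegative powers of the variable $z$, and $\Psi$ commutes with the quantum connections $\partial_a+z^{-1}a\,\star$.
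\item The Jacobian map $J(a):=(\partial_a\tau,\partial_a\varsigma_1,\ldots,\partial_a\varsigma_{r-1})$, $a\in H(\tX)$, is invertible over $\Lambda$.
\item $\tau^\circ:=\tau|_{Q=\ttau=0}$ lies in $q^{-1}H(X)[[q^{-1}]]$.
\item The values of $\tau,\varsigma_j,\Psi$ at $Q=\ttau=0$ are given by universal formulas in cup products, Chern classes of $N_{Z/X}$, and pull-backs and push-forwards between $X,Z,\tX,D$. The whole of $\tau,\varsigma_j,\Psi$ is uniquely reconstructed, by Birkhoff factorization, from these values and the genus zero Gromov--Witten invariants of $X$ and $Z$.
\end{enumerate}
The center $Z$ need not be connected; cf.\ \cite[Theorem 5.2 and its proof]{Fay26}.

\begin{proof}[Proof of Theorem {\rm\ref{bir}}]
The weak factorization theorem holds over $k$, with projective intermediate varieties \cite{AKMW02}, \cite{AT19}. So it suffices to prove that $\chi_{\tX}=\chi_X$ when $Z$ is a closed point or a smooth curve irreducible over $k$.

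The group $\Gamma$ acts on $\Lambda$ through its action on curve classes and on $H(\tX)$; it fixes $q$ and the complex constants. It preserves all the data listed in (iv). By the uniqueness in (iv), $\tau$ and $\varsigma_j$ are therefore $\Gamma$-invariant. (The same argument is used in \cite{Iri26} for the Hodge group.)

Now restrict $\ttau$ to the general element $\tilde t$ of $H(\tX)^\Gamma$ and replace $Q^\beta$ by $Q^{[\beta]}$. This is a $\Gamma$-invariant homomorphism from $\Lambda$ to the domain
\[
\Lambda':=\CC((q^{-1/(2r-2)}))[[Q,\tilde t\,]].
\]
From now on we work over $\Lambda'$. Then $\tau$ and $\varsigma_j$ take values in $H(X)^\Gamma$ and $H(Z)^\Gamma$, and $J$ is an invertible $\Gamma$-equivariant map.

Put $\Psi_0:=\Psi|_{z=0}$. The terms with $z^{-1}$ in (i) give $\Psi_0(a\star b)=J(a)\star\Psi_0(b)$. As $\Psi_0$ is surjective, associativity yields $J(a\star a')=J(a)\star J(a')$. So $J$ is a $\Gamma$-equivariant isomorphism of $\Lambda'$-algebras
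\begin{equation}\label{dec}
(H(\tX)\otimes\Lambda',\star_{\tilde t})\;\simeq\;
(H(X)\otimes\Lambda',\star_\tau)\times\prod\nolimits_j(H(Z)\otimes\Lambda',\star_{\varsigma_j}).
\end{equation}
Extend scalars to an algebraically closed field $\Omega\supset\Lambda'$. We identify the terms of \eqref{dec}.

The space $H^2(\tX)^\Gamma$ is spanned by $\pi^*H^2(X)^\Gamma$ and $D$. So $[\beta]$ is determined by $[\pi_*\beta]$ and $D\cdot\beta$. Hence $R_{\tX}\to\Lambda'$ is injective, and the left-hand side becomes $A(\tX)$.

Since $J$ is invertible on the $\Gamma$-invariants, the formal inverse function theorem shows that the coordinates of $\tau-\tau^\circ$ are part of a system of formal coordinates that can replace $\tilde t$. In these coordinates $R_X\to\Lambda'$ is the substitution $t\mapsto\tau^\circ+t$. It is well defined by (iii) and injective on the series \eqref{form}. Hence the first factor on the right becomes $A(X)$.

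Finally, stable maps have connected domains. So $(H(Z)\otimes\Omega,\star_{\varsigma_j})$ is the product of the algebras attached to the components of $\bar Z$. These have dimension $1$ or $2$ and contribute nothing to $\chi_{\tX}$. Thus $\chi_{\tX}=\chi_X$.

It remains to show that $\chi_{\PP^3}=0$. At $t=0$ the quantum algebra of $\PP^3$ is given by the equation $h^4=Q$, so its trace form is nondegenerate. Hence the trace form of $A(\PP^3)$ is nondegenerate, and all its local factors are one-dimensional.
\end{proof}

\section{Adding one variable}\label{one}

\begin{lemma}\label{idem}
Let $A$ be a finite-dimensional commutative algebra over an algebraically closed field of characteristic zero, and let $W$ be a finite group of its automorphisms. Assume that the $W$-module $A$ is a sum of trivial modules and of copies of an irreducible module $U$, and that the trace of some $w\in W$ on $U$ is an integer $\leqslant-2$. Then every local factor of $A$ is $W$-stable, and every local factor of dimension $\leqslant\dim U$ lies in $A^W$.
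\end{lemma}

\begin{proof}
The group $W$ permutes the identity elements of the local factors, and they are linearly independent. An orbit spans a transitive permutation module, which is the sum of one trivial module and of $a\geqslant0$ copies of $U$. The trace of $w$ on it is nonnegative and at most $1-2a$. So $a=0$, and the orbit is a point. Thus every local factor is $W$-stable. If $W$ acts on one of them nontrivially, then it contains a copy of $U$ as well as its invariant identity element.
\end{proof}

\begin{lemma}\label{weyl}
Let $\bar k\subseteq\CC$ and let $S$ be a standard surface with $K_S^2\leqslant4$. Then $U(S)$ is spanned by a root system of type ${\sf D}_n$, $n\geqslant4$, ${\sf E}_6$, ${\sf E}_7$ or ${\sf E}_8$. Its Weyl group $W$, acting on $H(S\times\PP^1)=H(S)\otimes H(\PP^1)$ through $H^2(S)$, acts on $A(S\times\PP^1)$ by algebra automorphisms.
\end{lemma}

\begin{proof}
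Let $B$ be the blowup of the complex plane at $N\geqslant3$ distinct points, and let $h,e_1,\ldots,e_N$ be the usual basis of $H^2(B)$. These surfaces form a smooth projective family with connected base. So the Gromov--Witten invariants of $B\times\PP^1$, written in this basis, do not depend on the points. Take general points. Exchanging two of them, or applying the quadratic transformation centered at the first three, presents $B$ as a blowup in a new way. The new basis is the image of the old one under the reflection in $e_i-e_j$, resp.\ in $h-e_1-e_2-e_3$. Hence these reflections preserve the Gromov--Witten invariants of $B\times\PP^1$. (For $B$ itself this is the Cremona symmetry of \cite{GP98}.)

If $S$ is a del Pezzo surface of Picard rank one, then $S_\CC$ is such a $B$ with $N=9-K_S^2\in\{5,6,7,8\}$. The listed roots generate the root system ${\sf D}_5$, ${\sf E}_6$, ${\sf E}_7$ or ${\sf E}_8$ spanning $K_S^\perp=U(S)$.

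Let $S$ be a conic bundle with $n=8-K_S^2\geqslant4$ singular geometric fibers. Contracting a component of each of them maps $S_\CC$ onto a ruled surface $\mathbf F_e$. Changing one choice changes the parity of $e$, so we may take $e$ odd. Deform $\mathbf F_e$, together with its ruling and the $n$ points, to $\mathbf F_1$ with $n$ general points. This deforms $S_\CC$ to a surface $B$ with $N=n+1$ and takes $f$ to $h-e_1$. The roots
\[
h-e_1-e_2-e_3,\quad e_2-e_3,\quad\ldots,\quad e_n-e_{n+1}
\]
form a basis of type ${\sf D}_n$ of the orthogonal complement of $K_B$ and $h-e_1$, i.e., of $U(S)$.

In both cases deformation invariance shows that \eqref{gal} holds on $S\times\PP^1$ for every $w\in W$ in place of $\gamma$. Moreover,
\begin{equation}\label{split}
H(S\times\PP^1)=H(S\times\PP^1)^\Gamma\oplus\big(U(S)\otimes H(\PP^1)\big),
\end{equation}
and $W$ acts trivially on the first summand. So $wt=t$ and $[w\beta]=[\beta]$. Hence $W$ preserves the product \eqref{prod}.
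\end{proof}

\begin{lemma}\label{char}
In the situation of Lemma {\rm\ref{weyl}}, $\chi_{S\times\PP^1}$ is the character of the sum of $U(S)^{\oplus2}$ and a trivial $\Gamma$-module. In particular, $\chi_{S\times\PP^1}\neq0$.
\end{lemma}

\begin{proof}
The $W$-module $U(S)$ is absolutely irreducible, of dimension at least $4$. It has an element of trace $\leqslant-2$. For ${\sf D}_n$ with even $n$, ${\sf E}_7$ and ${\sf E}_8$ take $-1$. For ${\sf D}_n$ with odd $n$ take the change of signs of $n-1$ coordinates; its trace is $2-n$. For ${\sf E}_6$ take the product of the reflections in four orthogonal roots; its trace is $-2$.

So Lemma \ref{idem} applies to $A=A(S\times\PP^1)$, and the local factors of dimension $\leqslant2$ lie in $A^W$. By \eqref{split}, $A^W=A^\Gamma$. Hence the other local factors together contain the whole nontrivial part of the $\Gamma$-module $A$.
\end{proof}

From now on $k$ is again an arbitrary field of characteristic zero.

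\begin{theorem}\label{U}
Let $S$ and $S'$ be standard surfaces such that $S\times\PP^1\approx S'\times\PP^1$ and $K_S^2\leqslant4$. Then $K_{S'}^2\leqslant4$, and the $\Gamma$-modules $U(S)$ and $U(S')$ are isomorphic.
\end{theorem}

\begin{proof}
Finitely many standard surfaces, their conic bundle structures and a given birational map are defined over a finitely generated subfield $k_0$. Over $k_0$ the Galois image on each geometric Picard group can only grow, while the classes $K$ and $f$ stay invariant. So the surfaces are standard over $k_0$, with the same spaces $U$. Also $\bar k_0$ embeds in $\CC$. Thus Theorem \ref{bir} and Lemma \ref{char} may be applied over $k_0$.

This shows, first, that $S\times\PP^1$ is nonrational, over any field of characteristic zero over which $S$ is standard. Suppose that $K_{S'}^2\geqslant5$. Over $k':=k(S')$ the surface $S'$ has a point, so it is rational by (b). Then $S\times\PP^1$ is rational over $k'$. But $k$ is algebraically closed in $k'$, so $S$ is still standard over $k'$. This is a contradiction.

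Hence $K_{S'}^2\leqslant4$. Over $k_0$ we have $\chi_{S\times\PP^1}=\chi_{S'\times\PP^1}$. Since $U(S)$ and $U(S')$ have no invariants, Lemma \ref{char} yields $U(S)\simeq U(S')$ over $k_0$, and therefore over $k$.
\end{proof}

\begin{theorem}\label{Z}
Let $F$ be an extension of $k$ of transcendence degree at most $2$, and let $u$ be a variable. If $F(u)$ is pure over $k$, then $F$ is pure over $k$.
\end{theorem}

\begin{proof}
By L\"uroth's theorem we may assume that $F=k(S)$ for a minimal smooth projective surface $S$. As $S\times\PP^1\approx\PP^2\times\PP^1$, the surface $S$ is unirational. So $S(k)\neq\varnothing$, and $S$ is geometrically rational by Castelnuovo's theorem. By (a) it is standard. Theorem \ref{U} with $S'=\PP^2$ gives $K_S^2\geqslant5$. By (b), $S$ is rational.
\end{proof}

\section{Adding two variables}\label{two}

\begin{theorem}\label{dP}
Let $S$ be a stably rational nonrational quartic del Pezzo surface. Then $S\times\PP^m$ is rational if and only if $m\geqslant2$.
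\end{theorem}

\begin{proof}
In view of Theorem \ref{Z}, we have to prove that $S\times\PP^2$ is rational.

Present $\bar S$ as the blowup of the plane at $p_1,\ldots,p_5$. Its sixteen lines are the exceptional curves $E_i$, the transforms $L_{ij}$ of the lines $p_ip_j$, and the transform of a conic. Its ten conic classes are $F_i:=h-E_i$ and $F_i':=-K_S-F_i$. The surface $S$ has a point, and it is minimal by (b). We use two facts from \cite[Proposition 4.1, Lemma 4.2 and its proof, Corollary 4.3]{TZ26}, which rely on \cite{KST89}. The $\Gamma$-module $\Pic\bar S$ is stably permutation. For a suitable presentation, the image of $\Gamma$ lies in the group called $I_3$ there; after renumbering, this group preserves the unordered pair of sets $\{F_1,F_2,F_3\}$, $\{F_1',F_2',F_3'\}$.

Hence the lattice $M$ spanned by $E_1-E_2$ and $E_2-E_3$ is $\Gamma$-stable. Modulo $M$, the sixteen lines fall into four single lines and the four triples
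\[
(E_1,E_2,E_3),\quad(L_{14},L_{24},L_{34}),\quad(L_{23},L_{13},L_{12}),\quad(L_{15},L_{25},L_{35}).
\]
So $\Gamma$ permutes these triples. We number them $0,1,2,3$.

Let $\mathcal T\to S$ be a universal torsor; it exists since $S(k)\neq\varnothing$, see \cite{CTS87}. Each line is cut out on $\bar{\mathcal T}$ by a regular function, unique up to a scalar, whose weight is the class of the line. Denote these functions by $\varepsilon_i$, $l_{ij}$. The $i$-th triple spans a three-dimensional space and defines a rational map $y_i\colon\bar{\mathcal T}\dashrightarrow\PP^2$. The four spaces are permuted semilinearly by $\Gamma$. So $(y_0,y_1,y_2,y_3)$ descends to a rational map from $\mathcal T$ to a $k$-form of $(\PP^2)^4$. Let $Y$ be the closure of its image.

{\it Step $1$}: $Y\approx S\times\PP^2$. Choose coordinates $z=(z_1,z_2,z_3)$ on the plane so that $p_1,p_2,p_3$ are the coordinate points, $p_4=(1,1,1)$ and $p_5=(c_1,c_2,c_3)$. The $c_j$ are distinct and nonzero. Using the cross product, we can normalize the functions so that $z_1=l_{23}\varepsilon_2\varepsilon_3$, and similarly for $z_2,z_3$, and $l_{ji}\varepsilon_j\varepsilon_i=(z\times p_i)_j$ for $i=4,5$. Then, with $j=1,2,3$,
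\begin{equation}\label{y}
y_0=(\varepsilon_j),\quad y_1=\Big(\frac{(z\times p_4)_j}{\varepsilon_j}\Big),\quad
y_2=(\varepsilon_jz_j),\quad y_3=\Big(\frac{(z\times p_5)_j}{\varepsilon_j}\Big).
\end{equation}
Hence $\bar k(Y)=\bar k(S)(\varepsilon_1/\varepsilon_2,\varepsilon_2/\varepsilon_3)$. This is the field generated by all semi-invariants with weights in $M$. So $Y$ is birational to the torsor over $S$ induced from $\mathcal T$ under the torus $T_M$ with character lattice $M$. As $\Pic\bar S$ is stably permutation, $\mathcal T$ is trivial over $k(S)$ by Hilbert's Theorem 90. Thus $Y\approx S\times T_M$. Every two-dimensional torus is rational \cite{Vos67}, and the claim follows.

{\it Step $2$}: {\it equations of $\bar Y$}. Let $\langle\ ,\,\rangle$ be the standard scalar product and $c:={\rm diag}(c_1,c_2,c_3)$. By \eqref{y}, on $\bar Y$ we have
\begin{equation}\label{eq}
\langle y_0,y_1\rangle=\langle y_1,y_2\rangle=\langle y_2,y_3\rangle=\langle y_3,cy_0\rangle=0.
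\end{equation}
Every component of the set \eqref{eq} in $(\PP^2)^4$ has dimension at least $4$. Project this set to $(y_0,y_2)$. The fiber is a point unless $y_2=y_0$ or $y_2=cy_0$. Over these two surfaces the fibers are lines, except for three fibers of dimension two. So the set \eqref{eq} is irreducible of dimension $4$, and it equals $\bar Y$.

{\it Step $3$}: {\it $Y$ is rational}. By Step 1, $Y$ is unirational. So there is a point $w=(w_0,\ldots,w_3)\in Y(k)$ with $w_0\neq w_2$. Project the $i$-th plane from $w_i$. This gives a rational map $\varphi$, defined over $k$, from $Y$ to a $k$-form of $(\PP^1)^4$. By Galois descent of vector spaces this form is a product of Weil restrictions of projective lines, so it is rational. It remains to check over $\bar k$ that $\varphi$ is birational.

Write \eqref{eq} as $B_i(y_i,y_{i+1})=0$, $i\in\mathbf Z/4$, and regard $w_i$ as vectors. The points with the same projections as a general $(v_0,\ldots,v_3)$ are $y_i=v_i+u_iw_i$, $u_i\in\bar k$. Since $B_i(w_i,w_{i+1})=0$, the equations become linear in $u_0,\ldots,u_3$:
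\[
B_i(w_i,v_{i+1})\,u_i+B_i(v_i,w_{i+1})\,u_{i+1}=-B_i(v_i,v_{i+1}).
\]
The determinant of this system is $\prod_iB_i(w_i,v_{i+1})-\prod_iB_i(v_i,w_{i+1})$. Each product consists of one nonzero linear form in each $v_i$. The forms in $v_1$ are $\langle w_0,v_1\rangle$ and $\langle v_1,w_2\rangle$, which are not proportional. So the determinant does not vanish identically, and the general fiber of $\varphi$ is one point.
\end{proof}

Surfaces as in Theorem \ref{dP} exist over $\QQ$, see \cite[Remark 4.4]{TZ26}. They also exist over $\CC(t)$. Indeed, the proof of \cite[Proposition 5.1]{TZ26} gives a stably rational quartic del Pezzo surface over $\CC(t)$ whose function field is that of a smooth cubic threefold, and this field is not pure over $\CC$ by \cite{CG72}.

\begin{corollary}\label{three}
For $k=\QQ$ and for $k=\CC(t)$, the least dimension of a nonrational variety $X$ with rational $X\times\PP^1$ is $3$. One may take $X=S\times\PP^1$, where $S$ is as in Theorem {\rm\ref{dP}}.
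\end{corollary}

\begin{proof}
Combine Theorems \ref{Z} and \ref{dP}.
\end{proof}

\begin{remark}
Theorem \ref{Z} also shows that the bound of \cite{SB04} for the Ch\^atelet surfaces of \cite{BCSS85} is sharp.
\end{remark}

\section{Split tori and linearizability}\label{tori}

For algebraically closed $k$, the following lemma is contained in \cite[Lemma 4 and Theorem 4]{Pop11}.

\begin{lemma}\label{tor}
Let $T$ be an $r$-dimensional split torus in $\Cr_n(k)$ with invariant field $F$. Then $k(x_1,\ldots,x_n)=F(u_1,\ldots,u_r)$, where the $u_i$ are semi-invariants, algebraically independent over $F$, whose weights form a basis of the character lattice. The torus $T$ is linearizable if and only if $F$ is pure over $k$, and then it is conjugate to a subtorus of $D_n$.
\end{lemma}

\begin{proof}
A faithful action of a torus is generically free. So the generic fiber of the rational quotient is a $T$-torsor over $F$, and it is trivial by Hilbert's Theorem 90. This gives the $u_i$. If $F$ is pure, then its free generators together with the $u_i$ form a system of coordinates in which $T$ is diagonal. Conversely, a split torus in ${\rm GL}_n$ is diagonalizable, and the invariant field of a subtorus of $D_n$ is freely generated by a basis of the lattice of invariant monomials.
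\end{proof}

\begin{theorem}\label{cr3}
\
\begin{enumerate}[\hskip 5mm\rm(a)]
\item Every split connected solvable algebraic subgroup of $\Cr_3(k)$ has a pure invariant field.
\item Every split torus in $\Cr_3(k)$ is conjugate to a subtorus of $D_3$. In particular, all maximal split tori are conjugate.
\item If $k=\QQ$ or $k=\CC(t)$, then $\Cr_4(k)$ contains a two-dimensional maximal split torus none of whose nontrivial subtori is linearizable.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) We may assume that the group is nontrivial. Homogeneous spaces of split connected solvable groups are rational \cite[Theorem 5]{Ros63}. So $k(x_1,x_2,x_3)$ is pure over the invariant field $F$, of positive transcendence degree. If this degree is $1$, apply Theorem \ref{Z}. Otherwise apply L\"uroth's theorem.

(b) This follows from (a) and Lemma \ref{tor}.

(c) Let $S$ be as in Theorem \ref{dP}. The torus $T=\mathbf G_m^2$ acts on the rational fourfold $S\times T$ by translations. Its invariant field is $k(S)$, and that of a one-dimensional subtorus is isomorphic to $k(S\times\PP^1)$. Neither is pure, so these tori are not linearizable. A split torus of dimension at least $3$ in $\Cr_4(k)$ is linearizable by Lemma \ref{tor} and L\"uroth's theorem. So it cannot contain $T$.
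\end{proof}

We end with an application over the complex numbers.

\begin{theorem}
Every torus in $\Cr_n(\CC)$ that fixes $x_4,\ldots,x_n$ is linearizable. There is a nonlinearizable torus in $\Cr_5(\CC)$ that fixes $x_5$.
\end{theorem}

\begin{proof}
Let $T\neq\{e\}$ be a torus fixing the field $k:=\CC(x_4,\ldots,x_n)$ pointwise, and let $F\supseteq k$ be its invariant field. By Lemma \ref{tor}, $k(x_1,x_2,x_3)=F(u_1,\ldots,u_r)$. So $F$ is pure over $k$, by Theorem \ref{Z} if $r=1$ and by L\"uroth's theorem if $r\geqslant2$. Hence $F$ is pure over $\CC$, and $T$ is linearizable.

Now take the torus of Theorem \ref{cr3}(c) for $k=\CC(x_5)$ and for the surface described before Corollary \ref{three}. It defines a torus in $\Cr_5(\CC)$ that fixes $x_5$. Its invariant field is that of a smooth cubic threefold, so it is not linearizable.
\end{proof}

\begin{thebibliography}{AKMW02}

\bibitem[AKMW02]{AKMW02} {\sc D. Abramovich, K. Karu, K. Matsuki, J. W\l odarczyk}, {\it Torification and factorization of birational maps}, J. Amer. Math. Soc. {\bf 15} (2002), 531--572.

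\bibitem[AT19]{AT19} {\sc D. Abramovich, M. Temkin}, {\it Functorial factorization of birational maps for qe schemes in characteristic $0$}, Algebra Number Theory {\bf 13} (2019), 379--424.

\bibitem[BCSS85]{BCSS85} {\sc A. Beauville, J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, P. Swinnerton-Dyer}, {\it Vari\'et\'es stablement rationnelles non rationnelles}, Ann. of Math. {\bf 121} (1985), 283--318.

\bibitem[Cai26]{Cai26} {\sc J. Cai}, {\it The quartic threefold is symplectically irrational}, preprint, 2026.

\bibitem[CKK25]{CKK25} {\sc L. F. Cavenaghi, L. Katzarkov, M. Kontsevich}, {\it Atoms meet symbols}, preprint, 2025.

\bibitem[CKPZ26]{CKPZ26} {\sc L. F. Cavenaghi, L. Katzarkov, D. Pomerleano, Zh. Zhang}, {\it An atomic approach to Shokurov's conic-bundle conjecture}, arXiv:2610.41174.

\bibitem[CG72]{CG72} {\sc C. H. Clemens, P. A. Griffiths}, {\it The intermediate Jacobian of the cubic threefold}, Ann. of Math. {\bf 95} (1972), 281--356.

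\bibitem[CTS87]{CTS87} {\sc J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc}, {\it La descente sur les vari\'et\'es rationnelles}, II, Duke Math. J. {\bf 54} (1987), 375--492.

\bibitem[Fay26]{Fay26} {\sc A. Fay}, {\it Equivariant irrationality of very general symmetric Verra fourfolds}, arXiv:2605.30439.

\bibitem[GX26]{GX26} {\sc T. Gong, S. Xu}, {\it Irrationality of the first stabilization of a complex smooth cubic threefold}, arXiv:2609.21642.

\bibitem[GP98]{GP98} {\sc L. G\"ottsche, R. Pandharipande}, {\it The quantum cohomology of blow-ups of $\PP^2$ and enumerative geometry}, J. Differential Geom. {\bf 48} (1998), 61--90.

\bibitem[Iri23]{Iri23} {\sc H. Iritani}, {\it Quantum cohomology of blowups}, arXiv:2307.13555.

\bibitem[Iri26]{Iri26} {\sc H. Iritani}, {\it Notes on the decomposition theorem for blowups}, arXiv:2604.10028.

\bibitem[Isk79]{Isk79} {\sc V. A. Iskovskikh}, {\it Minimal models of rational surfaces over arbitrary fields}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 43} (1979), 19--43.

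\bibitem[Isk96]{Isk96} {\sc V. A. Iskovskikh}, {\it Factorization of birational maps of rational surfaces from the viewpoint of Mori theory}, Russian Math. Surveys {\bf 51} (1996), 585--652.

\bibitem[KKPY25]{KKPY25} {\sc L. Katzarkov, M. Kontsevich, T. Pantev, T. Y. Yu}, {\it Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

\bibitem[KST89]{KST89} {\sc B. \`E. Kunyavski\u\i, A. N. Skorobogatov, M. A. Tsfasman}, {\it Del Pezzo surfaces of degree four}, M\'em. Soc. Math. France {\bf 37} (1989).

\bibitem[Nag67]{Nag67} {\sc M. Nagata}, {\it A theorem on valuation rings and its applications}, Nagoya Math. J. {\bf 29} (1967), 85--91.

\bibitem[Pop11]{Pop11} {\sc V. L. Popov}, {\it Some subgroups of the Cremona groups}, arXiv:1110.2410.

\bibitem[Ros63]{Ros63} {\sc M. Rosenlicht}, {\it Questions of rationality for solvable algebraic groups over nonperfect fields}, Ann. Mat. Pura Appl. {\bf 61} (1963), 97--120.

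\bibitem[Sh-B04]{SB04} {\sc N. I. Shepherd-Barron}, {\it Stably rational irrational varieties}, in: {\it The Fano Conference}, Univ. Torino, Turin, 2004, pp.\ 693--700.

\bibitem[TZ26]{TZ26} {\sc Yu. Tschinkel, Zh. Zhang}, {\it Universal torsors over quartic del Pezzo surfaces and stable rationality}, arXiv:2608.20029.

\bibitem[Vos67]{Vos67} {\sc V. E. Voskresenski\u\i}, {\it On two-dimensional algebraic tori}, II, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 31} (1967), 711--716.

\end{thebibliography}

\end{document}
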